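\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\oCP}{\overline{\mathbb{CP}}{}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}

\title{Pinwheels and stable bundles in almost toric rational surfaces}
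\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper classifies the Lagrangian pinwheels in every symplectic rational surface with $c_1\cdot[\om]>0$. These are the rational surfaces that admit almost toric fibrations, and there is no bound on the number of blowups. A mod $p$ homology class carries a pinwheel exactly when it is the first Chern class of a slope stable exceptional bundle of rank $p$. The pinwheel is then unique up to symplectomorphism, and it is visible in an almost toric fibration. On the way, we extend a numerical form of a theorem of Kuleshov and Orlov from del Pezzo surfaces to stable bundles on rational surfaces of any degree. An example in the ten-fold blowup of $\CP^2$ shows that the positivity condition cannot be dropped.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A {\bf Lagrangian $(p,q)$-pinwheel} in a symplectic $4$-manifold $(X,\om)$ is a copy of the skeleton $L_{p,q}$ of the rational homology ball $B_{p,q}$. It is a Lagrangian disc attached to a circle by a map of degree $p$, so that $L_{2,1}=\RP^2$. Orienting the disc gives the pinwheel a {\bf class} in $H_2(X;\Z/p)$. Pinwheels appear in almost toric fibrations (ATFs) over the segments that join a node to the boundary along its eigenline, and such pinwheels are called {\bf visible}.

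Evans and Smith \cite{ES} showed that the pinwheels in $\CP^2$ are governed by the Markov numbers. Brendel and Schlenk \cite{BS} studied them as barriers, and their uniqueness was proved in \cite{ABEHS}. In other rational surfaces the answer depends on $[\om]$. Results there concern $\RP^2$ \cite{BLW,SS} and pinwheels of type $(p,1)$ in special classes \cite{A,AH}. Evans asked in \cite[Problem J.7]{E} how the set of pinwheels varies with $[\om]$. Magill \cite{M} found a tree of pinwheels in the one-point blowups $H_b$ of $\CP^2$ while constructing full fillings by ellipsoids, and asked in \cite[Remark 1.3(iv)]{M} for analogues of the results known for $\CP^2$.

Here we treat all {\bf positive} rational surfaces, meaning those with $c_1\cdot[\om]>0$. By \cite{LMN2}, these are exactly the rational surfaces that admit an ATF. They include every closed toric $4$-manifold, and every symplectic form on a blowup of $\CP^2$ in at most nine points.

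A {\bf K\"ahler model} of $(X,\om)$ is a smooth projective rational surface $S$ with an isometry $\Pic S\cong H^2(X;\Z)$ that matches the canonical classes and makes $[\om]$ ample. A holomorphic bundle $E$ on $S$ is {\bf exceptional} if $\Hom(E,E)=\mathbb C$ and $\Ext^1(E,E)=\Ext^2(E,E)=0$. A real class is {\bf generic} if it is orthogonal to no nonzero integral class. We can now state the main theorems, which are proved in Section~\ref{sec:main}.

\begin{thm}\label{thm:exist}
Let $(X,\om)$ be a positive rational surface, $p\ge2$, and $\xi\in H_2(X;\Z/p)$. The following are equivalent.
\begin{itemize}
\item[(i)] $\xi$ is the class of a Lagrangian pinwheel.
\item[(ii)] Some K\"ahler model of $(X,\om)$ carries an exceptional bundle of rank $p$ that is slope stable for $[\om]$ and has $c_1\equiv\xi \pmod p$.
\end{itemize}
If $[\om]$ is generic, they are also equivalent to the following condition on the lattice.
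\begin{itemize}
\item[(iii)] $\xi\equiv c_1(v)\pmod p$ for a member $v$ of rank $p$ of an $[\om]$-sorted helix, in the sense of Definition~\ref{def:helix}.
\end{itemize}
\end{thm}

The second theorem also applies to the {\bf pin-ellipsoids} $E_{p,q}(\alpha,\beta)$, which are the standard neighborhoods of $L_{p,q}$.

\begin{thm}\label{thm:unique}
Let $(X,\om)$ be a positive rational surface.
\begin{itemize}
\item[(i)] Every Lagrangian pinwheel in $X$ is visible in some ATF.
\item[(ii)] Two pinwheels with the same $p$ and the same class are related by a symplectomorphism that acts trivially on homology.
\end{itemize}
More generally, if $\alpha+\beta<c_1\cdot[\om]$, then the standard fibration on any embedded $E_{p,q}(\alpha,\beta)$ extends to an ATF on $X$, and two embeddings with the same class are related by such a symplectomorphism.
\end{thm}

When $X$ is toric, these symplectomorphisms are Hamiltonian by \cite{LLW}. So Hamiltonian isotopy classes of pinwheels in any closed toric $4$-manifold are classified by Theorem~\ref{thm:exist}.

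The proof has an algebraic consequence. Hacking \cite{H} associated an exceptional bundle to a degeneration with a Wahl singularity. On a del Pezzo surface every exceptional bundle arises in this way; see \cite{H,P,UZ}. This rests on the theorem of Kuleshov and Orlov \cite{KO} that the bundle lies in a full exceptional collection, whose proof uses the ampleness of $-K$.

\begin{cor}\label{cor:alg}
Let $S$ be any smooth projective rational surface, $H$ an ample class with $K\cdot H<0$, and $E$ an $H$-stable exceptional bundle of rank at least $2$. Then $[E]$ belongs to a numerically exceptional basis of $K_0(S)$. Moreover, up to twisting and dualizing, $E$ has the Chern character of Hacking's bundle for a Wahl degeneration of a K\"ahler model of $(S,H)$, on whose central fiber $H$ is ample.
\end{cor}

Positivity is needed in an essential way, as soon as it can fail.

\begin{prop}\label{prop:sharp}
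There is a symplectic form on $\CP^2\#10\oCP^2$ for which the class $c_1 \bmod 3$ carries a Lagrangian $(3,1)$-pinwheel. This class carries no pinwheel for any positive form with the same $c_1$. In particular, no deformation of the form and the pinwheel makes the pinwheel visible.
\end{prop}

To pass from pinwheels to bundles, we replace the pinwheel by a chain of spheres and complete the chain to an anticanonical cycle. This step is in the spirit of Li and Ning \cite{LN}, and it lets us apply the theory of symplectic log Calabi--Yau pairs \cite{LM1,LM2,LMN1,LMN2} and then Hacking's theorem. To pass from bundles to pinwheels, we follow the bundle along the polarizations $[\om]+tK$, breaking it up at each wall. We then return along the same line while carrying a full basis of $K_0$. This basis is the data of an almost toric base diagram, by a construction that goes back to Hille and Perling \cite{HiP1,P}. The wall crossings are modeled on the flips and antiflips of \cite{HTU,EU}. Walls for exceptional bundles on Hirzebruch surfaces were studied by Coskun and Huizenga \cite{CH}.

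\begin{rmk}{\bf (Future Work)}
We classify one pinwheel at a time. The base diagrams of Section~\ref{sec:helix} display many disjoint pinwheels, but we do not classify disjoint unions. We also give no classification when $c_1\cdot[\om]\le0$. Proposition~\ref{prop:sharp} shows that a different list is needed there.
\end{rmk}

\section{Background and Definitions}

We identify homology with cohomology, and write $\La=H_2(X;\Z)$ and $K=-c_1$. In intersection products, $\om$ stands for $[\om]$. We put
\[ \ka(\eta)=-K\cdot\eta,\qquad k(A)=\tfrac12(A^2-K\cdot A). \]
A closed symplectic $4$-manifold with $b_1=0$ and $\ka(\om)>0$ is rational \cite{Liu}.

\subsection{Pinwheels}
Fix coprime integers $0<q<p$. The manifold $B_{p,q}$ has an ATF whose base is the wedge spanned by $(0,1)$ and $(p^2,pq-1)$, with a node on the ray through $(p,q)$; see \cite{E,ABEHS}. The pinwheel $L_{p,q}$ lies over the segment from the vertex to the node. The pin-ellipsoid $E_{p,q}(\alpha,\beta)$ is the preimage of the closed triangle whose legs have affine lengths $\alpha,\beta$, with the node inside it. Embeddings of closed sets are understood to extend to a neighborhood.

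As in \cite{Kh,ABEHS}, a pinwheel in $X$ is the image of $L_{p,q}$ under a symplectic embedding of a neighborhood. By contracting along the Liouville flow, we see that it is the core of an embedded copy of each sufficiently small rescaling of a given pin-ellipsoid.

The manifold $B_{p,q}\cong B_{p,p-q}$ is also the Milnor fiber $\{xy=z^p+1\}/\mu_p$ of the {\bf Wahl singularity} $\frac1{p^2}(1,pq-1)$, where $\mu_p$ acts with weights $(1,-1,q)$. The volume form $dx\wedge dz/x$ has weight $q$. Hence the class $\xi$ of a $(p,q)$-pinwheel satisfies
\begin{equation}\label{eq:q} K\cdot\xi\equiv\pm q\pmod p. \end{equation}

\subsection{Symplectic divisors}
A {\bf chain} $T=T_1\cup\dots\cup T_\ell$ consists of embedded symplectic spheres, where consecutive ones meet once, transversally and positively, and all others are disjoint. We also write $T$ for its total class, so that $T^2+K\cdot T=-2$. A {\bf cycle} is a circular configuration of at least two such spheres with total class $-K$. A chain or cycle is {\bf orthogonal} if its intersections are $\om$-orthogonal. This can be arranged by a small isotopy \cite{Go}. A {\bf deformation} of it is a path of symplectic forms together with an isotopy through chains or cycles.

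We use the following results. Here $(Y,\om)$ is a rational surface and $J$ is a tame almost complex structure.
\begin{itemize}
\item[(F1)] \cite{T,LL}. If $k(A)\ge0$, then one of $A$ and $K-A$ is zero or is represented by a possibly reducible $J$-holomorphic curve.
\item[(F2)] \cite{Z}. If $b_2\ge3$, the $K$-negative extremal rays of the cone of $J$-curves are spanned by $J$-holomorphic exceptional spheres, and the cone theorem holds. So there is such a sphere of least area $t_0$, and $\om+t_0K$ is nonnegative on all $J$-curves.
\item[(F3)] \cite{LM1,LM2}, \cite[Sec.~2.1]{LMN1}. Every cycle deforms to a holomorphic cycle in a K\"ahler surface. Two orthogonal cycles in $(Y,\om)$ with homologous components are related by a symplectomorphism that acts trivially on homology.
\item[(F4)] \cite[Thm.~1.2.12]{MO}, \cite[Sec.~2.1]{LMN1}. If two orthogonal chains, for two cohomologous forms on $Y$, are joined by a deformation, then a diffeomorphism isotopic to the identity matches the forms and the chains.
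\item[(F5)] \cite{LMN2}. Every orthogonal cycle is the preimage of the boundary of the base of an ATF.
\end{itemize}

The next two lemmas are standard, and we include short proofs.

\begin{lemma}\label{lem:recog}
An isometry between the homology lattices of two positive rational surfaces that preserves $K$ and $[\om]$ is induced by a symplectomorphism.
\end{lemma}
\begin{proof}
For $b_2\le2$, this is the classification of symplectic forms on $\CP^2$ and on ruled surfaces. Otherwise, let $e$ be an exceptional class of least area among those of both surfaces, and let $e'$ be the corresponding class in the other surface. As $K-e'$ has negative area, (F1) represents $e'$ by a $J$-curve for generic $J$. Some component has negative square, so it is an exceptional sphere. By minimality its class is $e'$. Blow down $e$ and $e'$, use induction, and apply the connectedness of the space of ball embeddings \cite{Mc2}.
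\end{proof}

\begin{lemma}\label{lem:germ}
Let $T\subset Y$ be an orthogonal chain and $g$ a symplectic embedding of a neighborhood of $T$ with $g(T_i)=T_i$ for all $i$. Then $g$ agrees near $T$ with a Hamiltonian diffeomorphism of $Y$ that preserves each $T_i$.
\end{lemma}
\begin{proof}
Near an intersection point, choose coordinates $(z,w)$ in which $T$ is the union of the axes. Rescaling joins $g$ to its derivative, which lies in the connected group $Sp(2)\times Sp(2)$. Cutting off the generating Hamiltonians by functions of $|z|^2,|w|^2$ keeps their flows tangent to the axes. So we may assume that $g$ is the identity near the intersection points.

Consider the restriction of $g$ to $T_i$ together with its normal derivative. For an end component this lies in a connected group. For an interior component its isotopy class is given by two integers: the twisting of an annulus, and the winding number of the normal derivative. Cutting off the two full rotations at $T_i\cap T_{i+1}$ changes these integers arbitrarily, and affects only $T_i$ and $T_{i+1}$. Working from left to right, we make all the integers vanish. We can then make $g$ the identity to first order along $T$, and hence near $T$ by Moser's argument.
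\end{proof}

\subsection{Exceptional bundles}
On a projective rational surface $S$, a class in $K_0(S)$ is determined by its rank, $c_1$ and Euler characteristic. So $K_0(S)$ and its Euler form $\chi$ depend only on the lattice $\Pic S$ and $K$. For a class of rank $r>0$, put $\nu=c_1/r$ and $\Delta=\nu^2/2-\mathrm{ch}_2/r$. Riemann--Roch gives
\begin{equation}\label{eq:RR}
\chi(v,v')=rr'\bigl(1+k(\nu'-\nu)-\Delta-\Delta'\bigr).
\end{equation}
We call $v$ {\bf exceptional} if $\chi(v,v)=1$. In that case $\Delta=\frac12(1-r^{-2})$ and $c_1^2\equiv-1\pmod r$.

For a real class $\eta$, the {\bf slope} of $v$ is $\eta\cdot\nu$, and {\bf stable} means slope stable. The ample classes for which a bundle is stable form an open convex cone. We use the usual boundedness results and filtrations \cite{HL}, which hold for real polarizations. Suppose $F,F'$ are semistable. Then Serre duality gives
\begin{equation}\label{eq:sign}
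0<\eta\cdot(\nu'-\nu)<\ka(\eta)\ \Longrightarrow\ \Hom(F',F)=\Ext^2(F',F)=0,\ \text{ so }\ \chi(F',F)\le0 .
\end{equation}

\begin{thm}[{Hacking \cite[Thm.~1.1]{H}}]\label{thm:H}
Let $Z$ be a projective surface with one singular point, of type $\frac1{p^2}(1,pq-1)$. Suppose it has a $\Q$-Gorenstein smoothing with rational general fiber $S$. Then $H_2(S)$ has index $p$ in $H_2(Z)$, and $S$ carries an exceptional bundle $E$ of rank $p$ with
\[ H_2(Z)=H_2(S)+\Z\,c_1(E)/p,\qquad K\cdot c_1(E)\equiv\pm q \pmod p. \]
The bundle $E$ is stable for every line bundle on the family that is ample on the fibers.
\end{thm}

\section{The Result of Cutting Out a Pinwheel}

Intersect the wedge with finitely many rational half-planes to get an unbounded Delzant polygon, and let $P$ be the compact region that is cut off. We assume that the node lies inside $P$. Let $\alpha,\beta$ be the affine lengths of the two legs of $P$.

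Suppose the preimage $B$ of $P$ is embedded in a positive rational surface $X$, with pinwheel class $\xi$. Removing the interior of $B$ and collapsing the new boundary gives a closed symplectic manifold $(Y,\om_Y)$. It contains a negative definite orthogonal chain $T$ with a given toric neighborhood. We call $(Y,T)$ a {\bf cut} of $X$. If $P$ corresponds to the minimal resolution, then $T$ is the {\bf Wahl chain}, and we can take $P$ arbitrarily small. The inverse operation is then the rational blowdown \cite{S}.

The class $-K$ has a representative that agrees near $B$ with the preimage of the boundary of the wedge. Cutting deletes the part over the legs of $P$ and adds $T$. Thus
\begin{equation}\label{eq:area}
\om_Y\cdot(K_Y+T)=\alpha+\beta-\ka(\om).
\end{equation}
In particular, $Y$ is a positive rational surface if $\alpha+\beta<\ka(\om)$.

Let $\La_\xi=\{a\in\La: a\cdot\xi\equiv0 \bmod p\}$. Its dual lattice is $\La_\xi^*=\La+\Z\,\xi/p$.

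\begin{lemma}\label{lem:lattice}
\begin{itemize}
\item[(i)] We have $T^\perp=\La_\xi$. The orthogonal projections of $K_Y$ and $[\om_Y]$ to $T^\perp$ are $K$ and $[\om]$.
\item[(ii)] $\La$ is the only unimodular lattice between $\La_\xi$ and $\La_\xi^*$.
\item[(iii)] The lattice $H_2(Y)$, with its classes $K_Y$, $T_i$ and its sublattice $\La_\xi$, is determined by $(\La,K,\pm\xi)$ and the toric model of $T$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $M$ be the complement of the interior of $B$. The map $H_2(X)\to H^2(B)=\Z/p$ is intersection with $\xi$, and it is onto by \eqref{eq:q}. The sequence of the pair $(X,M)$ gives $H_2(M)=\La_\xi$ and $H_1(M)=0$. The sequence of $(Y,M)$ then shows that $H_2(M)=T^\perp$ and that the $T_i$ span a primitive sublattice $\langle T\rangle$. This proves (i).

The discriminant group of $\langle T\rangle$ is $H_1(\partial B)=\Z/p^2$. So $H_2(Y)$ is obtained by gluing along an isomorphism $\gamma:\langle T\rangle^*/\langle T\rangle\to\La_\xi^*/\La_\xi$. This cyclic group has only one subgroup of order $p$, which proves (ii).

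For (iii), we show that $\gamma$ is unique. Any other choice is $u\gamma$ for a unit $u$. Write $K_Y=K+K_T$, where $K_T\in\langle T\rangle^*$ is fixed by adjunction. Both gluings send $K_T$ to $K$, which has order $p$ by \eqref{eq:q}. Hence $u=1+jp$.

The function $k$ is integral on $H_2(Y)$. So $k(\gamma y)\bmod\Z$ is determined by $y$, and $k(ug)\equiv k(g)$ for a generator $g$ of $\La_\xi^*/\La_\xi$. As $pg\in\La$,
\[ k(ug)=k(g)+k(jpg)+jp\,g^2\equiv k(g)+jp\,g^2\pmod\Z. \]
The denominator of $g^2$ is exactly $p^2$. Therefore $p$ divides $j$, and $u=1$.
\end{proof}

We will often use the following remark. If $\La_{\xi'}=\La_\xi$ and $K\cdot\xi'\equiv\pm K\cdot\xi$ is a unit, then
\begin{equation}\label{eq:pm} \xi'\equiv\pm\xi \pmod p. \end{equation}

\begin{prop}\label{prop:cycle}
Let $T$ be an orthogonal chain in a rational surface $(Y,\om)$ with $\om\cdot(K+T)<0$. Then there is a sphere $C$ such that $T\cup C$ is an orthogonal cycle. Moreover, $T\cup C$ deforms to a holomorphic cycle in a projective surface $Y_c$ on which $[\om]$ is ample, and on which every curve of negative square outside the cycle is a $(-1)$-curve.
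\end{prop}
\begin{proof}
{\it Step 1: after a deformation, $T$ is a proper subchain of a cycle.} We use induction on $b_2$, and allow $T$ to be empty. Choose a tame $J$ making $T$ holomorphic.

If $Y=\CP^2$, then $T$ has degree at most two and can be completed by lines. Suppose $b_2=2$. Then $Y$ has a $J$-holomorphic ruling with fiber class $f$, which for $S^2\times S^2$ we take to be the class of smaller area. Let $\sigma$ be the rational class with $\sigma^2=0$ and $\sigma\cdot f=1$, so that $K=-2\sigma-2f$. Write $T=a\sigma+bf$. If $T\ne\emptyset$, then $(a-1)(b-1)=0$.
\begin{itemize}
\item If $a\ge3$, then $b=1$ and $(a-2)\,\om\cdot\sigma<\om\cdot f$. This is impossible. Indeed, $\om\cdot\sigma\ge\om\cdot f$ for the trivial bundle, while for the nontrivial bundle $a$ is even and $2\om\cdot\sigma>\om\cdot f$.
\item If $a=2$, then $T+f=-K$, and a general fiber completes $T$.
\item If $a\le1$, then $T$ lies in the union of two disjoint smooth sections and two fibers. These are symplectic after we add a large multiple of an area form of the base.
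\end{itemize}

Now let $b_2\ge3$, and let $e$ be a $J$-holomorphic exceptional sphere of least area $t_0$. Suppose first that $e$ is a component of $T$ or that $e\cdot T\le1$. Blowing down $e$ gives a chain $\bar T$, and does not increase $\om\cdot(K+T)$. By induction, $\bar T$ lies in a cycle after a deformation. The deformation class of the blowup depends only on the type of its center, and not on its size or position \cite{LM1}. We choose a small blowup as follows.
\begin{itemize}
\item If $e$ misses $T$, blow up a smooth point of the cycle outside $\bar T$.
\item If $e\not\subset T$ and $e\cdot T=1$, blow up a general point of the appropriate component of $\bar T$.
\item If $e\subset T$, blow up the appropriate intersection point of the cycle.
\end{itemize}
In each case we get a cycle with $T$ as a proper subchain.

It remains to treat $e\not\subset T$ with $e\cdot T\ge2$. Put $F=K+T+e$. Then
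\[ k(F)=F\cdot e=e\cdot T-2\ge0,\qquad \om\cdot F<t_0. \]
Since $K-F$ has negative area, $F$ is zero or effective by (F1). Let $G$ be any nonzero effective class with $k(G)\ge0$ and area less than $t_0$. By (F2), each of its components pairs nonnegatively with $K$. So $G^2\ge K\cdot G\ge0$, and hence $k(K+G)\ge0$. By (F1), $K+G$ is zero or is another such class, with area smaller by $\ka(\om)>0$.

This process stops, so $F=-cK$ with $c\ge0$. If $c>0$, then $F^2\ge K\cdot F\ge0$ forces $K^2=0$. This gives $0=k(F)=F\cdot e=c$, a contradiction. So $T+e=-K$. By adjunction $e$ meets $T$ only in its two ends, and a small perturbation of $e$ completes $T$.

{\it Step 2: returning to $\om$.} Smooth the intersection points outside $T$, so that the rest of the cycle is a single sphere $C$. By (F3), deform further to a K\"ahler pair. After a small change of complex structure there are no $(-2)$-curves disjoint from the cycle \cite{F}. By adjunction, all negative curves outside the cycle are then $(-1)$-curves. Call this surface $Y_c$.

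The class $[\om]$ is positive on the $T_i$, on $C=-K-T$, on exceptional classes, and on curves of nonnegative square. So it is ample by the Nakai--Moishezon criterion for real classes. K\"ahler forms make up a convex set, so the deformation can be continued to a form in the class $[\om]$. Make the cycle orthogonal and apply (F4) to $T$.
\end{proof}

\section{Helices and Base Diagrams}\label{sec:helix}

In this section $S$ is a projective rational surface, $\La=\Pic S$, and $n=b_2+2$ is the rank of $K_0(S)$. Note that $K^2=12-n$.

\begin{definition}\label{def:helix}
A {\bf thread} of period $m$ is a sequence $(v_i)_{i\in\Z}$ of exceptional classes of ranks $r_i>0$ such that
\[ v_{i+m}=v_i\otimes\Oo(-K),\qquad \chi(v_j,v_i)=0\quad\text{for } i<j<i+m. \]
A {\bf helix} is a thread of period $n$. The {\bf edges} of a thread are the classes $A_i=\nu_{i+1}-\nu_i$. The thread is {\bf $\eta$-sorted} if $\eta\cdot A_i>0$ for all $i$.
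\end{definition}

By Serre duality, it suffices to check the vanishing on one period. A period of a helix has a unitriangular Gram matrix, so it is a basis of $K_0(S)$. For $i<j<i+m$ and $D=\nu_j-\nu_i$, formula \eqref{eq:RR} gives
\begin{equation}\label{eq:D}
D^2+K\cdot D=-r_i^{-2}-r_j^{-2},\qquad \chi(v_i,v_j)=-r_ir_j\,K\cdot D.
\end{equation}
Polarizing the first identity shows that, for $m\ge3$,
\begin{equation}\label{eq:AA}
A_{i-1}\cdot A_i=r_i^{-2},\qquad A_i\cdot A_j=0\quad\text{if } j\not\equiv i,\,i\pm1 \pmod m.
\end{equation}

The fan in the next proof is that of \cite{HiP1,P}. We construct it directly, because we need to identify the class of the pinwheel.

\begin{prop}\label{prop:polygon}
Let $(v_i)$ be an $\eta$-sorted helix with $r_1\ge2$. Then there is an almost toric rational surface $(X',\om')$ and an isometry $H_2(X')\cong\La$ that preserves $K$ and sends $[\om']$ to $\eta$, such that $c_1(v_1) \bmod r_1$ is the class of a visible pinwheel.
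\end{prop}
\begin{proof}
{\it The normals.} For $x\in K_0(S)$, put $w(x)=(r(x),-K\cdot c_1(x))\in\Z^2$. Then
\[ \det(w(x),w(y))=\chi(x,y)-\chi(y,x). \]
Let $f_1,\dots,f_n$ be the basis with $\chi(v_j,f_i)=\delta_{ij}$, and put $w_i=w(f_i)$. Then $f_1=v_1$, $\chi(f_i,f_i)=1$, and $\chi(f_i,f_j)=0$ for $i<j$. The class of a point is $\sum r_jf_j$. Define
\[ u_0=(0,1),\qquad u_i=u_{i-1}-r_iw_i, \]
so that $u_n=u_0$. Pairing $f_i$ with the point class gives $r(f_i)=r_i+\sum_{j<i}r_j\det(w_i,w_j)$. This says that $\det(w_i,u_{i-1})=r_i$. Hence $u_i$ is the image of $u_{i-1}$ under an integral transvection, so it is primitive, and $\det(u_{i-1},u_i)=r_i^2$.

We claim that
\begin{equation}\label{eq:close} \textstyle\sum_{i=1}^n u_i\otimes A_i=0. \end{equation}
The left side equals $\sum w_i\otimes c_1(v_i)-(0,1)\otimes K$. Given $a\in\La$, let $x$ have rank $0$, first Chern class $a$ and Euler characteristic $0$. Then $x=-\sum(a\cdot c_1(v_i))f_i$. Applying $w$ gives $\sum(a\cdot c_1(v_i))w_i=(0,K\cdot a)$, which proves the claim.

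The $u_i$ wind once around the origin. Otherwise, a generic linear function $\phi$ would be positive on two nonadjacent maximal arcs of indices. For such an arc $I$, put $P_I=\sum_{i\in I}\phi(u_i)A_i$. By \eqref{eq:AA} and \eqref{eq:close}, $P_I\cdot A_j\ge0$ for $j\in I$, with strict inequality at the ends of $I$. So $P_I^2>0$. The classes of the two arcs are orthogonal, which contradicts the Hodge index theorem.

{\it The polygon.} By \eqref{eq:close}, there is a convex polygon with inward normals $u_i$ and affine side lengths $\eta\cdot A_i$. Let $Z$ be its toric orbifold, with boundary divisors $D_i$. The classes $D_i$ and $A_i$ satisfy the same linear relations \eqref{eq:close} and have the same products \eqref{eq:AA}. These determine the self-intersections. So $D_i\mapsto A_i$ is an isometry $H_2(Z;\Q)\to\La\otimes\Q$. It preserves $K$ and sends the symplectic class to $\eta$.

In coordinates where $u_{i-1}=(0,1)$, we have $w_i=(r_i,a_i)$ and $u_i=(-r_i^2,1-r_ia_i)$. So the $i$th corner is the $T$-singularity $\frac1{r_i^2}(1,r_ia_i-1)$, with Milnor number $\gcd(r_i,a_i)^2-1$. Noether's formula \cite{HP} says that $K^2+n$ plus the sum of the Milnor numbers is $12$. As $K^2=12-n$, every corner is smooth or a Wahl singularity. The first corner has $a_1=-K\cdot c_1(v_1)$.

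{\it The pinwheel.} Insert a node at each corner. This replaces the corner by a rational ball $B_i$ and gives an almost toric manifold $X'$, which is rational \cite{LS}. We have $H_2(Z)=H_2(X',\bigsqcup B_i)$, and this group is generated by the $D_i$. The boundaries of $D_{i-1}$ and $D_i$ are opposite generators of $H_1(B_i)=\Z/r_i$. So $H_2(X')$ consists of the classes $\sum x_iD_i$ with $x_{i-1}\equiv x_i\pmod{r_i}$ for all $i$, where $x_0=x_n$. Such a class maps to
\[ \textstyle\sum_i(x_{i-1}-x_i)\nu_i-x_nK\in\La. \]
Both lattices are unimodular, so $H_2(X')=\La$.

Let $\xi$ be the class of the pinwheel in $B_1$. Dropping the congruence at $i=1$ gives the group $H_2(X',B_1)=\La_\xi^*$. Hence $\La_\xi^*\subset\La+\Z\nu_1$, and equality holds by comparing indices. By \eqref{eq:q} and \eqref{eq:pm}, $\xi\equiv\pm c_1(v_1)$.
\end{proof}

A thread is {\bf $\eta$-stable} if its members are the classes of $\eta$-stable exceptional bundles. We postpone the proof of the following result to Section~\ref{sec:details}.

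\begin{prop}\label{prop:extend}
Let $\eta$ be a generic ample class on $S$ with $\ka(\eta)>0$. Then every $\eta$-sorted, $\eta$-stable thread is contained in an $\eta$-sorted helix.
\end{prop}

\section{Proof of Main Theorems}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
It suffices to prove the statements about pin-ellipsoids. Take two embeddings with the same class $\xi$. Choose a region $P$ that is slightly larger than the triangle, so that both embeddings extend over it and the sum of its legs is less than $\ka(\om)$. Let $(Y,T)$ and $(Y',T')$ be the two cuts.

By Lemma~\ref{lem:lattice}, there is an isometry $H_2(Y)\to H_2(Y')$ that is the identity on $\La_\xi$ and matches the canonical classes and the chains. It also matches the symplectic classes, since $T_i$ and $T_i'$ have equal areas. By Lemma~\ref{lem:recog}, it is induced by a symplectomorphism. By \eqref{eq:area} and Proposition~\ref{prop:cycle}, both chains are completed to orthogonal cycles by one sphere. So (F3) lets us choose the symplectomorphism to send each $T_i$ to $T_i'$.

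By Lemma~\ref{lem:germ}, we may assume that it respects the given toric neighborhoods. Its restriction to $Y\setminus T$ then extends over the deleted regions to a symplectomorphism of $X$ that carries one embedding to the other. This map is the identity on $\La_\xi$, and hence on $\La$.

Next, (F5) gives an ATF on $Y$ whose boundary contains $T$. Near $T$ it is toric, with the same edges as the given model. By Lemma~\ref{lem:germ}, we may assume that the two fibrations agree near $T$. Gluing back the standard fibration over $P$ gives the required ATF on $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
(i)$\Rightarrow$(ii). Take a small cut along the Wahl chain $T$, and let $Y_c$ be the surface of Proposition~\ref{prop:cycle}. Contracting $T$ gives a projective surface $Z$ with one Wahl singularity and $H_2(Z)=\La_\xi^*$. Since $T$ is negative definite and each $T_i$ has positive area,
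\[ [\om_Y]=[\om]-\textstyle\sum\eps_iT_i,\qquad \eps_i>0. \]
So $[\om]$ is positive on every curve outside $T$, and it is ample on $Z$.

The class $-K_Z$ is effective, being the image of $C$. Thus $H^2(Z,T_Z)^*=\Hom(T_Z,\Oo(K_Z))$ injects into the space of reflexive $1$-forms on $Z$, which is zero. As in \cite[Prop.~3.1]{HP}, $Z$ therefore has a $\Q$-Gorenstein smoothing. Line bundles extend over the smoothing because $H^2(\Oo_Z)=0$. The general fiber $S$ has $b_1=0$ and $K\cdot\om<0$, so it is rational.

The lattice $H_2(S)$ is unimodular and lies in $\La_\xi^*$, so it equals $\La$ by Lemma~\ref{lem:lattice}(ii). Write $[\om]$ as a positive combination of finitely many ample line bundles on $Z$. These are ample on nearby fibers. So $S$ is a K\"ahler model, and the bundle $E$ of Theorem~\ref{thm:H} is $[\om]$-stable. By \eqref{eq:q} and \eqref{eq:pm}, $c_1(E)\equiv\pm\xi$. Replace $E$ by its dual if necessary.

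\medskip
(ii)$\Rightarrow$(iii)$\Rightarrow$(i) {\it for generic $[\om]$.} The twists $E(-iK)$ form a sorted stable thread of period one. Proposition~\ref{prop:extend} gives (iii). Proposition~\ref{prop:polygon} and Lemma~\ref{lem:recog} show that (iii) implies (i).

\medskip
(ii)$\Rightarrow$(i) {\it in general.} Choose a convex open neighborhood $U$ of $[\om]$ consisting of classes of positive symplectic forms near $\om$, which are ample on $S$ and for which $E$ is stable. Each generic $\eta\in U$ admits a pinwheel in the class $\xi$. By Lemma~\ref{lem:lattice}(iii), the cuts of these pinwheels along the Wahl chain all have the same lattice. Fix one generic $\eta_0\in U$, and form $Y_c$ and $Z$ for it as above. We claim that $[\om]$ is ample on $Z$.

It is positive on $C$, since $\om\cdot C=\ka(\om)$, and on curves of nonnegative square. Let $\Gamma$ be a $(-1)$-curve of $Y_c$. Apply (F1) to the class $\Gamma$ in arbitrarily small cuts for a generic $\eta\in U$. This gives
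\[ \eta\cdot\Gamma\ge0\qquad\text{or}\qquad\eta\cdot\Gamma\le-\ka(\eta)<0. \]
By density this holds for all $\eta\in U$. Since $U$ is connected and $\eta_0\cdot\Gamma>0$, the first case always occurs. Since $U$ is open, $\om\cdot\Gamma>0$. This proves the claim.

Hence $Y_c$ has a K\"ahler form in a class $[\om]-\sum\eps_iT_i$. Make $T$ orthogonal and rationally blow it down. The result is a positive rational surface containing a pinwheel. By Lemma~\ref{lem:lattice} and \eqref{eq:pm}, its lattice is $\La$, its canonical and symplectic classes are $K$ and $[\om]$, and the pinwheel has class $\pm\xi$. By Lemma~\ref{lem:recog}, it is $(X,\om)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
For the first statement, perturb $H$ to a generic class and use Proposition~\ref{prop:extend}. For the second, apply (ii)$\Rightarrow$(i) to a K\"ahler form in the class $H$, and then the proof of (i)$\Rightarrow$(ii). An exceptional class is determined by its rank and $c_1$.
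\end{proof}

\section{The details of Proposition~\ref{prop:extend}}\label{sec:details}

Throughout this section $\eta$ is generic and ample, $\ka(\eta)>0$, and $\eta_t=\eta+tK$. We say that a thread is sorted or stable {\bf at time $t$} if it is so for $\eta_t$. Let $t_{\max}$ be the last time at which $\eta_t$ is nef. For $0\le t\le t_{\max}$ we have $\ka(\eta_t)>0$ unless $\eta_t=0$. This is clear if $K^2\le0$, and otherwise it follows from the Hodge index theorem.

By genericity, $K$ is injective on $\eta_t^\perp\cap\La$. So this lattice has rank at most one. We record a consequence.

\begin{lemma}\label{lem:two}
Suppose $\eta_\tau^2>0$ and $\ka(\eta_\tau)>0$, and that a thread is sorted just before or just after time $\tau$. Then at most two of its members have any given slope at time $\tau$.
\end{lemma}
\begin{proof}
Otherwise the period is at least three, and two consecutive edges lie in $\eta_\tau^\perp$. They are then positive multiples of a class of negative square. This contradicts \eqref{eq:AA}.
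\end{proof}

The next lemma is an application of Mukai's argument, as in \cite{KO}. A sheaf $G$ is {\bf rigid} if $\Ext^1(G,G)=0$.

\begin{lemma}\label{lem:rigid}
Let $G$ be a rigid torsion-free sheaf whose Harder--Narasimhan slopes for $\eta$ differ by less than $\ka(\eta)$. Then its Harder--Narasimhan factors are $F_1^{\oplus m_1},\dots,F_s^{\oplus m_s}$, where the $F_i$ are stable exceptional bundles of strictly decreasing slopes, and $\chi(F_i,F_j)=0$ for $i<j$.
\end{lemma}
\begin{proof}
Let $G_i$ be the factors of the Gieseker filtration. All groups $\Ext^2(G_i,G_j)$ vanish by Serre duality. Let $G'\subset G$ be a step of the filtration, with quotient $G''$. Then $\Hom(G',G'')=0$ and $\Ext^1(G,G)\to\Ext^1(G',G'')$ is onto. So $\Ext^*(G',G'')=0$. It follows that $\Ext^1(G',G')=\Ext^1(G',G)$ and $\Ext^1(G'',G'')=\Ext^1(G,G'')$. Both are quotients of $\Ext^1(G,G)$, so they vanish. By induction each $G_i$ is rigid. For $i<j$ the numbers $\chi(G_i,G_j)$ are nonpositive, and they vanish because $\chi(G',G'')=0$ at each step.

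Since $\chi(G_i,G_i)>0$, we have $\Delta(G_i)<\frac12$. As $\eta$ is generic, sheaves of equal slope have equal $\nu$. By \eqref{eq:RR}, any two of them with $\Delta<\frac12$ have $\chi>0$. Thus the $G_i$ have distinct slopes. For the same reason, all Gieseker stable factors of $G_i$ are isomorphic to one sheaf $F_i$, and $F_i$ is exceptional. So $G_i=F_i^{\oplus m_i}$.

The congruence $c_1^2\equiv-1\pmod r$ shows that no sheaf of smaller rank has the same $\nu$ as $F_i$. So $F_i$ is slope stable. Its double dual is then stable, so $\chi(F_i^{**},F_i^{**})\le1$. By \eqref{eq:RR}, this forces $F_i=F_i^{**}$.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $u,w$ be exceptional classes with $\chi(w,u)=0$, $\chi(u,w)=-\delta<0$, $r(u)\ge0$ and $r(w)>0$. Let $v=xu+yw$ be an exceptional class of positive rank, with $x,y\in\Z$.
\begin{itemize}
\item[(i)] We have $x,y\ge0$, and $x\le\delta y$ if $y>0$.
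\item[(ii)] The class $v$ belongs to a basis $(v',v'')$ of $\Z u+\Z w$ made of exceptional classes of positive rank, with nonnegative coefficients, such that $\chi(v'',v')=0$ and $\chi(v',v'')=\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $x^2+y^2-\delta xy=1$. This excludes $xy<0$. It also gives $x(\delta y-x)=y^2-1$ and $y(\delta x-y)=x^2-1$, and (i) follows. For (ii), take $\bigl((\delta x-y)u+xw,\ v\bigr)$ if $x>0$, and $(w,\ u+\delta w)$ if $x=0$.
\end{proof}

Suppose a helix is sorted just after time $\tau$, and two neighbors $(u,w)$ have equal slopes at time $\tau$. Their edge $A$ has $K\cdot A>0$, so $\chi(u,w)<0$ by \eqref{eq:D}. Replacing $(u,w)$ by a pair from Lemma~\ref{lem:pair}, in every period, gives a new helix. The new pair has the same slope at time $\tau$, and its edge has $K\cdot A<0$, so it is sorted just before time $\tau$. We call this an {\bf antiflip}.

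\begin{lemma}\label{lem:sweep}
Let $0\le a<b<t_{\max}$. Let $\Cc$ be a thread that is sorted on $(a,b]$ and is contained in a helix sorted at time $b$. Then $\Cc$ is contained in a helix that is sorted just after time $a$.
\end{lemma}
\begin{proof}
Let $t$ decrease from $b$, and draw the slope of each member as a strand in the plane. When two strands meet, perform an antiflip that keeps one of the two classes. The other strand crosses over and continues as the new class, whose $\nu$ lies between the two old ones. Order the $n$ periodic families of strands, with those of $\Cc$ first, and always keep the earlier one. The members of $\Cc$ do not meet each other, so they never change. We must show that the process is finite.

Suppose that the families before a given one change only finitely often. Consider a time interval in which they do not change. There they are disjoint straight lines, and they are locally finite since $\ka(\eta_t)$ is bounded below. A strand in the given family changes only when it crosses one of these lines. After crossing a line it moves away from it, so all its crossings are in the same direction. Its speed in that direction, which is $\pm K\cdot\nu$, decreases at each crossing. So it crosses only finitely many lines. The claim follows by induction on the families.
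\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extend}]
We use induction on $b_2$, and then on the sum of the $r_i^2$ over a period of the thread $\Cc$. We write members of $\Cc$ as bundles. If $S=\CP^2$, a period of $\Cc$ is an exceptional collection by \eqref{eq:sign}. It extends to a full exceptional collection of bundles, and these have increasing slopes \cite{KO}. So assume $b_2\ge2$.

Let $\tau$ be the first time at which $\Cc$ fails to be sorted and stable, or $\tau=t_{\max}$ if this comes first. All members are semistable at time $\tau$. It suffices to find a helix that contains $\Cc$ and is sorted just before time $\tau$. Lemma~\ref{lem:sweep} then gives one that is sorted just after time $0$, and hence at time $0$ because $\eta$ is generic.

Suppose that $\eta_\tau^2>0$. Group the members into {\bf blocks} of equal slope at time $\tau$. By Lemma~\ref{lem:two}, a block is a single bundle $E$ or a pair $(E,E')$. We attach a rigid bundle $G$ to each block. For a single bundle, let $G=E$. For a pair, $\Ext^*(E',E)=0$ by \eqref{eq:sign}. As in \cite{HiP2}, form the universal extension
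\[ 0\to E'\otimes\Ext^1(E,E')^*\to U\to E\to0, \]
and let $G=U\oplus E'$. The long exact sequences show that $G$ is rigid. In both cases $G$ is semistable at time $\tau$, and the classes of its displayed summands span the same lattice as the block.

\medskip
{\it Case 1: $\tau<t_{\max}$.} Choose $t>\tau$ close to $\tau$ with $\eta_t$ generic. Apply Lemma~\ref{lem:rigid} to each $G$ and $\eta_t$. By boundedness, if $t$ is close enough, the resulting stable bundles have the same slope as $G$ at time $\tau$. List them all in order of their slopes at time $t$, and call the list $\Cc'$.

We check that $\Cc'$ is a thread. Within a block, the required vanishing is part of Lemma~\ref{lem:rigid}. Let $G'$ be a later block, less than a period after $G$. Then $\chi(G',G)=0$. This number is a positive combination of the pairings between their factors, and each pairing is nonpositive by \eqref{eq:sign}. So they all vanish.

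By Lemma~\ref{lem:two}, each block gives at most two members of $\Cc'$. If it gives one, then the block is a single bundle that is still stable at time $t$. If it gives two, say $(u,w)$, then $\chi(u,w)<0$, and the members of the block are nonnegative combinations of $u$ and $w$ by Lemma~\ref{lem:pair}. In that case the sum of the squared ranks drops. This is clear for a single bundle. A pair $(E,E')$ is a basis of $\Z u+\Z w$ with $\chi(E,E')>0$, so it differs from $\{u,w\}$, and the sum drops again. By the definition of $\tau$, some block gives two members.

By induction and Lemma~\ref{lem:sweep}, $\Cc'$ is contained in a helix sorted just after time $\tau$. Antiflip each pair of neighbors that meet at time $\tau$. If the pair comes from a block of $\Cc$, choose the new pair to contain that block. This is possible by Lemma~\ref{lem:pair}, or by using the block itself when it is a pair. Otherwise, keep the member of $\Cc$ if the pair has one. The resulting helix contains $\Cc$.

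\medskip
If $\tau=t_{\max}$, then by the cone theorem and genericity, $\eta_\tau$ vanishes on exactly one extremal ray. It is spanned by a $(-1)$-curve or by the fiber of a $\CP^1$-bundle.

\medskip
{\it Case 2: the ray is spanned by a $(-1)$-curve $e$.} Let $\pi:S\to\bar S$ contract $e$. Then $\eta_\tau=\pi^*\bar\eta$, where $\bar\eta$ is ample and $\ka(\bar\eta)>0$. It is generic because $\bar\eta\cdot a=\eta\cdot(a+(K\cdot a)e)$ for $a\in e^\perp$.

For each block, $\Hom(G,G(K+e))=0$ by semistability. By Serre duality and rigidity, $G|_e$ is rigid. So, after twisting by a multiple of $e$, it is a sum of copies of $\Oo_e$ and $\Oo_e(-1)$. We get a sequence
\[ 0\to\pi^*\bar G\to G\to\Oo_e(-1)^{\oplus s}\to0, \]
where $\bar G$ is a $\bar\eta$-semistable bundle. Since $\Ext^*(\pi^*\bar G,\Oo_e(-1))=0$ and $\Ext^2(\Oo_e(-1),G)=0$, the bundle $\bar G$ is rigid. By Lemma~\ref{lem:rigid}, $\bar G$ is a power of a stable exceptional bundle $F$.

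Write $F(c)=\pi^*F\otimes\Oo(ce)$. We have $\chi(\Oo_e(-1),F(0))=-r(F)$, and $F(1)=F(0)+r(F)\,\Oo_e(-1)$ in $K_0(S)$. Apply Lemma~\ref{lem:pair}(i) and undo the twist. We find an integer $c$ such that each member of the block is a nonnegative rational combination of $F(c)$ and $F(c+1)$.

Number the blocks by $a\in\Z$, with period $l$. Let $F_a$ be the bundle on $\bar S$ attached to block $a$. Let $I_a$ be the set of the one or two integers that occur in it with positive coefficient. Then $I_{a+l}=I_a-1$. By \eqref{eq:RR},
\[ \chi\bigl(F_b(c'),F_a(c)\bigr)=\chi(F_b,F_a)-\tfrac12\,r(F_a)\,r(F_b)\,(c-c')(c-c'-1). \]
For $a<b<a+l$, both terms on the right are nonpositive, the first by \eqref{eq:sign}. As $\Cc$ is a thread, both vanish for all $c\in I_a$ and $c'\in I_b$. So $(F_a)$ is a sorted stable thread on $\bar S$, and $I_a-I_b\subset\{0,1\}$.

After renumbering and twisting $\Cc$ by a multiple of $e$, we therefore have
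\[ I_1\subset\{0,1\},\qquad I_2=\dots=I_l=\{0\}. \]
Indeed, if some $I_a$ has two elements, make it the first. Otherwise the $I_a$ are single integers, which drop exactly once in each period.

By induction, $(F_a)$ lies in a $\bar\eta$-sorted helix $(\bar v_i)$ with $\bar v_1=F_1$. The sequence
\[ \bigl(\Oo_e(-1),\ \pi^*\bar v_1,\ \dots,\ \pi^*\bar v_{n-1}\bigr) \]
has a unitriangular Gram matrix, and it contains the blocks $2,\dots,l$. Replace its first two terms by a pair of positive ranks that contains the first block, using Lemma~\ref{lem:pair} or the block itself. This gives a period of a helix containing $\Cc$. One edge vanishes at time $\tau$ and has $K\cdot A<0$, and the others are positive at time $\tau$. So the helix is sorted just before time $\tau$.

\medskip
{\it Case 3: the ray is spanned by the fiber $f$ of a $\CP^1$-bundle.} Here $\eta_\tau$ is a positive multiple of $f$. Each member is semistable on the general fiber, since otherwise its relative Harder--Narasimhan filtration would destabilize it just before time $\tau$. So $r$ divides $c_1\cdot f$. After a twist, $c_1$ is a multiple of $f$, and $c_1^2\equiv-1\pmod r$ gives $r=1$.

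Define $\sigma$ as in Proposition~\ref{prop:cycle}. By \eqref{eq:D}, the difference $a\sigma+bf$ of two members less than a period apart satisfies $(a-1)(b-1)=0$. So two members with the same degree on $f$ differ by $f$. Twisting by $-K$ raises this degree by two. Hence there are line bundles $N,N'$, whose degrees on $f$ differ by one, such that $\Cc$ lies in the helix generated by $\bigl(N,N(f),N',N'(f)\bigr)$. This helix is sorted just before time $\tau$.
\end{proof}

\section{Relation to Hirzebruch Surfaces and Nonpositive Forms}

We first explain how the base diagrams of \cite{M} fit into this picture.

\begin{example}
Let $X=H_b$, with $[\om]=L-bE$, and put $f=L-E$. To a tuple $(d,m,p,q)$ of \cite{M}, associate the exceptional class $F$ of rank $q$ with $c_1=dL-mE$. The seed triples of \cite{M}, together with $\Oo$, give the helices of line bundles
\[ \bigl(\Oo,\ \Oo(f),\ \Oo(L+(n+2)f),\ \Oo(L+(n+3)f)\bigr). \]
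The recursion parameters of a triple are $t_\rho=\chi(F_\lambda,F_\mu)$ and $t_\lambda=\chi(F_\mu,F_\rho)$. So the $x$ and $y$ mutations of triples are mutations of helices, and each triple $\mathcal T$ gives a helix $(\Oo,F_\lambda,F_\mu,F_\rho)$. The polygon of Proposition~\ref{prop:polygon} is Magill's quadrilateral $Q(\mathcal T)$. For instance, its first side has length $\om\cdot\nu(F_\lambda)=(d_\lambda-m_\lambda b)/q_\lambda$. By Theorem~\ref{thm:exist}, the pinwheel at a corner survives a change of $b$ for exactly as long as a stable bundle with that class exists.
\end{example}

We end with the example that shows the role of positivity. It is an antiflip, in the sense of \cite{EU}, of the $(-4)$-curve in a Coble surface.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Blow up the ten nodes of a rational plane sextic. The resulting surface $S$ contains a smooth rational curve of square $-4$ in the class $-2K$. Blow up a point of this curve, and then a general point of the exceptional curve. This gives a K\"ahler surface $Y$ with a chain $T_1,T_2,\Gamma$ of squares $-5,-2,-1$, and
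\[ K_Y=-\tfrac12T_1+\tfrac12T_2+\tfrac32\Gamma. \]
The first two curves form the Wahl chain for $(p,q)=(3,1)$. Let $X$ be its rational blowdown. The projection $\bar\Gamma$ of $\Gamma$ to $T^\perp$ has $\bar\Gamma^2=-\frac49$ and $\bar\Gamma=\frac23K$.

Blowing down $T$ inside a neighborhood of $T\cup\Gamma$ gives a symplectic filling of $L(4,1)$ with $b_2=1$. Its homology lies in $\Z\bar\Gamma$, which contains no class of square $-1$, so the filling is minimal. By \cite{Mc1}, it is the disc bundle of Euler number $-4$. Diffeomorphisms of $L(4,1)$ extend over this bundle. Hence $X$ is diffeomorphic to $S=\CP^2\#10\oCP^2$. Since $K^2=-1$ and $\frac23K\in\La_\xi^*$, the pinwheel has class $\xi\equiv\pm K\pmod3$.

Now suppose a positive form $\om'$ with the same $K$ has a pinwheel in this class. By Lemma~\ref{lem:lattice}, its small cuts have the lattice of $Y$, and so contain a class $\Gamma$ with $k(\Gamma)=0$ and $\bar\Gamma=\frac23K$. As the cut shrinks, the areas of $\Gamma$ and $K_Y-\Gamma$ tend to $\frac23K\cdot\om'$ and $\frac13K\cdot\om'$. Both are negative, which contradicts (F1). The last statement follows because an almost toric rational surface is positive.
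\end{proof}

\end{document}
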